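\documentclass[oneside]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[all]{xy}
\usepackage{hyperref}
\numberwithin{equation}{section}

\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\vcd}{vcd}
\newcommand{\iHom}{\underline{\Hom}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Lef}{\mathbb{L}}
\newcommand{\Sph}{\mathbf{S}}
\newcommand{\HZ}{\mathbf{H}}
\newcommand{\KQ}{\mathbf{KQ}}
\newcommand{\KGL}{\mathbf{KGL}}
\newcommand{\KW}{\mathbf{KW}}
\newcommand{\kq}{\mathbf{kq}}
\newcommand{\kgl}{\mathbf{kgl}}
\newcommand{\SH}{\mathcal{SH}}
\newcommand{\DM}{\mathcal{DM}}
\newcommand{\GW}{\mathrm{GW}}
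\newcommand{\ri}{[\rho^{-1}]}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{introA}{Theorem \ref{thm:picard}}
\newtheorem*{introB}{Corollary \ref{cor:kq}}
\newtheorem*{introC}{Theorem \ref{thm:existence}}
\newtheorem*{introD}{Theorem \ref{thm:rank}}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}

\title[Lifting invertible motives]{Lifting invertible motives and the Picard group of Hermitian $K$-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that over any field of characteristic zero every invertible motive lifts to an invertible motivic spectrum, uniquely up to an invertible module over the Grothendieck--Witt ring. This expresses the Picard groups of the stable motivic category and of very effective Hermitian $K$-theory in terms of the Picard group of motives. The main tool is an analog of Grothendieck's existence theorem for the slice tower. As an application, we show that over $\C$ the Picard group of 2-complete Hermitian $K$-theory has infinite rank.
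\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Let $\Sph$ be the motivic sphere spectrum over a field $k$ of characteristic zero, and $\HZ$ the motivic cohomology spectrum, whose modules form Voevodsky's category $\DM(k)$. The unit of $\HZ$ factors as $\Sph\to\kq\to\kgl\to\HZ$, through the very effective covers of Hermitian $K$-theory $\KQ$ and algebraic $K$-theory $\KGL$. In topology the corresponding maps $\mathbb S\to ko\to ku\to H\Z$ are isomorphisms on Picard groups, and every invertible $KO$-module is a suspension of $KO$. This paper asks what becomes of these facts in motivic homotopy theory.

There are two difficulties. First, the Hopf map $\eta$ is not nilpotent, so that descent along $\KQ\to\KGL$ only sees $\eta$-complete modules \cite{heard}. Second, invertible objects need not be cellular. Examples coming from affine quadrics were found by Hu \cite{hu} and Bachmann \cite{bac_quadrics}, and Vishik determined the group that their mod 2 motives generate \cite{vishik}. Complete calculations are known for some cellular categories. Heard showed that over $\C$ the invertible cellular $\KQ^\wedge_2$-modules are the suspensions of the unit, which form a group $\Z\oplus\Z/4$ \cite{heard}; see \cite{kumallagov} for a recent result of the same kind on isotropic spectra. Without cellularity, the strongest general statement we know of is Bachmann's theorem that $\Pic(\SH(k))\to\Pic(\DM(k))$ is injective if $k$ has finite 2-cohomological dimension \cite{bac_cons}. We determine the image and the kernel of this map.

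\begin{introA}
For every field $k$ of characteristic zero there is a short exact sequence
\[
0\to\Pic(\GW(k))\to\Pic(\SH(k))\to\Pic(\DM(k))\to 0 .
\]
\end{introA}

Here $\Pic(\GW(k))$ is the Picard group of the Grothendieck--Witt ring. It vanishes for fields with at most one ordering and for number fields, and then invertible motivic spectra correspond bijectively to invertible motives. It does not vanish in general, see Remark \ref{rem:picgw}. The sequence is a motivic counterpart of the theorem of Fausk--Lewis--May on equivariant spectra \cite{flm}, in which the Burnside ring plays the part of $\GW(k)$. For Hermitian $K$-theory we deduce the following.

\begin{introB}
The maps $\Pic(\SH(k))\to\Pic(\kq)$ and $\Pic(\kgl)\to\Pic(\DM(k))$ are isomorphisms. Hence $\Pic(\kq)\to\Pic(\kgl)$ is surjective with kernel $\Pic(\GW(k))$.
\end{introB}

The proof uses the slice tower $R_n=\Sph/f_n\Sph$, which is a tower of nilpotent extensions of $R_1=\HZ$. An invertible motive lifts to each stage of this tower, and the problem is to show that such a formal lift comes from a compact spectrum. Let $\vcd(k)$ be the Galois cohomological dimension of $k(\sqrt{-1})$, let $\rho$ be the class of $-1$, and let $(-)^\omega$ denote compact objects.

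\begin{introC}
If $\vcd(k)<\infty$, then the square of symmetric monoidal $\infty$-categories
\[
\xymatrix{
\SH(k)^\omega\ar[r]\ar[d] & \varprojlim_n\Mod(R_n)^\omega\ar[d]\\
\Mod(\Sph\ri)^\omega\ar[r] & \varprojlim_n\Mod(R_n\ri)^\omega
}
\]
is cartesian. If in addition $k$ has no ordering, then the top functor is an equivalence.
\end{introC}

No completion appears in the top left corner. That this corner embeds in the pullback is close to the slice convergence theorems of Levine \cite{lev_conv} and Bachmann--Elmanto--{\O}stv{\ae}r \cite{beo}. The idea of using slice convergence to compare spectra with motives comes from \cite{bac_cons}, see also \cite{bondarko}. The new point is essential surjectivity. It rests on showing that certain inverse limits of effective spectra are effective, for which we use Levine's formula for the zero slice.

We then lift motives attached to elliptic curves with complex multiplication. Each such curve gives, at each split prime $p$, a $p$-adic factorization $S^{2,1}\simeq X\otimes\overline X$. This shows that Heard's calculation is far from describing all invertible modules.

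\begin{introD}
Over $\C$, the Picard groups of $\Sph^\wedge_p$, $\KQ^\wedge_p$ and $\KGL^\wedge_p$ have infinite rank for every prime $p$, whether or not the tensor product is completed. So do the Picard groups of $\Sph[\eta^{-1}]$ and of Witt theory $\KW=\KQ[\eta^{-1}]$.
\end{introD}

\begin{rem}
We do not compute $\Pic(\DM(k))$. In particular, we do not decide whether $\Pic(\SH(\C))\cong\Z^2$, although Theorem \ref{thm:picard} turns this into a question about motives. Theorem \ref{thm:rank} is a lower bound, and its examples do not give modules over the uncompleted spectrum $\KQ$.
\end{rem}

\subsection*{Conventions}
The field $k$ always has characteristic zero. We work with $\infty$-categories as in \cite{ha}. A ring spectrum is a commutative algebra $A$ in $\SH(k)$, and $\Pic(A)$ is the group of invertible objects of $\Mod(A)$. A motive is an $\HZ$-module, and $\iHom$ is the internal Hom.

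\section{Background}
This section collects what we need about slices, about inverting $\rho$, and about Picard groups.

\subsection{Connectivity and slices}
For $E\in\SH(k)$ and a smooth $k$-scheme $U$, let $E(U)$ be the spectrum of maps from $\Sigma^\infty_+U$ to $E$, and put $\pi_{a,b}E(U)=[\Sigma^{a,b}\Sigma^\infty_+U,E]$. We omit $U$ when it is $\Spec(k)$. By passing to filtered colimits, we allow $U$ to be a semi-localization of a smooth scheme, or the spectrum of a finitely generated extension $F$ of $k$. If $U$ is semi-local and connected with function field $F$, then $\pi_{a,b}E(U)\to\pi_{a,b}E(F)$ is injective \cite{chk}.

We recall some results of Morel \cite{morel}. The groups $\pi_{a,b}E(F)$ detect whether $E$ is zero. We call $E$ \emph{$c$-connective} if they vanish for $a-b<c$, and \emph{bounded below} if this holds for some $c$. This defines the homotopy $t$-structure. The spectra $\Sph$ and $\HZ$ are connective, with $\pi_{-n,-n}\Sph=K^{MW}_n(k)$ and $\pi_{-n,-n}\HZ=K^M_n(k)$. In particular $\pi_{0,0}\Sph=\GW(k)$.

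A spectrum is \emph{$n$-effective} if it lies in the localizing subcategory generated by the $\Sigma^{0,n}\Sigma^\infty_+U$, and \emph{infinitely effective} if this holds for all $n$. We write $f_nE\to E$ for the $n$-effective cover and $s_nE=f_nE/f_{n+1}E$ for the $n$-th slice. The colimit of the $f_nE$ as $n\to-\infty$ is $E$. Connectivity and effectivity add under tensor products, and hence also under relative tensor products over connective and effective ring spectra. We say that $E$ is \emph{bounded} if it is $c$-connective and $c$-effective for some $c\in\Z$. Compact modules over a connective and effective ring spectrum are bounded.

We use the following four facts.
\begin{enumerate}
\item[(S1)] The functors $f_n$ preserve connective spectra \cite[Prop.~4]{bac_slices}.
\item[(S2)] We have $s_0\Sph\simeq\HZ$ \cite{voe_zero}. For $n\ge1$, the slice $s_n\Sph$ is a finite sum of spectra $\Sigma^{m,n}\HZ/\ell^r$ with $\ell$ prime and $m\ge n$. Indeed, by \cite[Thm.~2.12]{rso} it is the sum over $s$ of the $(2n-s,n)$-suspensions of motivic cohomology with coefficients in $\mathrm{Ext}^{s,2n}_{MU_*MU}(MU_*,MU_*)$. These groups are finite, and zero for $s>n$.
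\item[(S3)] Let $\hat\Delta^j_F$ be the semi-localization of the algebraic $j$-simplex over $F$ at its vertices. Then $(s_0E)(F)$ is the geometric realization of $E(\hat\Delta^\bullet_F)$. This is due to Levine \cite{lev_coniveau}, and its use as a test for effectivity is taken from \cite{bf}.
\item[(S4)] Suppose $\vcd(k)<\infty$. If $E$ is bounded below and $\ell$ is prime, then for fixed $a,b$ and $F$ the group $\pi_{a,b}f_n(E/(\ell,\rho))(F)$ is zero for $n\gg0$ \cite[Sec.~5]{beo}. Here $\rho\colon\Sph\to\Sigma^{1,1}\Sph$ is induced by $-1\in\mathbb G_m(k)$.
\end{enumerate}

The $n$-effective spectra form a tensor ideal among the effective ones. Hence $t_nE=E/f_nE$ is a localization of effective spectra that is compatible with the tensor product. We obtain a tower of ring spectra $R_n=t_n\Sph$ for $n\ge 1$, with $R_1=\HZ$. They are connective by (S2).

\begin{lem}\label{lem:modules}
Let $R$ be an effective ring spectrum with $s_0\Sph\xrightarrow{\sim}s_0R$, and suppose $E\simeq s_nE$. Then $E$ has a unique $R$-module structure, and it is restricted along $R\to s_0R\simeq\HZ$.
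\end{lem}
\begin{proof}
An $R$-module structure is a map of associative algebras $R\to f_0\iHom(E,E)$. If $A$ is 1-effective, then $A\otimes E$ is $(n+1)$-effective and has no non-zero maps to $E$. So $f_0\iHom(E,E)$ is $t_1$-local. Since $\Sph\to R$ is a $t_1$-equivalence, the space of such algebra maps is contractible. The same holds with $\HZ$ in place of $R$, which gives the last claim.
\end{proof}

In particular, the decomposition in (S2) is one of $\HZ$-modules, and for an $R_{n+1}$-module $M$ there is a cofiber sequence
\begin{equation}\label{eq:layer}
s_n\Sph\otimes_\HZ(\HZ\otimes_{R_{n+1}}M)\to M\to R_n\otimes_{R_{n+1}}M .
\end{equation}
By induction, $\HZ\otimes_{R_n}-$ is conservative.

\subsection{Inverting $\rho$}
Let $E\ri$ be the colimit of the $\Sigma^{j,j}E$ along $\rho$, and put $\Gamma E=\fib(E\to E\ri)$. Both functors are given by tensoring with their value on $\Sph$, and both preserve $n$-effective spectra. The first preserves connectivity, and the second lowers it by at most one. Every $\Sph\ri$-module is infinitely effective, since $\Sph\ri\simeq\Sigma^{j,j}\Sph\ri$ for all $j$.

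After inverting 2 we have $E\simeq\Gamma E\oplus E\ri$, which is Morel's decomposition into plus and minus parts \cite{bac_real}. The rational plus part of $\Sph$ is $\HZ\otimes\Q$ \cite[Thms.~16.1.4 and 16.2.13]{cd}. Thus $\HZ\otimes\Q$ is an idempotent algebra, and
\begin{equation}\label{eq:rational}
\HZ\ri\otimes\Q\simeq0,\qquad \Gamma f_1\Sph\otimes\Q\simeq0 .
\end{equation}

Let $\mathfrak X$ be the profinite space of orderings of $k$, and write $C(\mathfrak X,-)$ for locally constant functions. Bachmann identified $\Mod(\Sph\ri)$ with the category of sheaves of spectra on $\mathfrak X$ \cite{bac_real}. It is therefore generated by its unit, and it is zero if $k$ has no ordering.

\begin{lem}\label{lem:real}
On $\pi_{0,0}$ the map $\Sph\ri\to\HZ\ri$ is the reduction $C(\mathfrak X,\Z)\to C(\mathfrak X,\F_2)$. It induces an isomorphism on Picard groups.
\end{lem}
\begin{proof}
We have $\pi_{0,0}\Sph\ri=C(\mathfrak X,\Z)$ by Bachmann's theorem. Since $K^M_*=K^{MW}_*/\eta$ and $\rho(2+\eta\rho)=0$, the ring $\pi_{0,0}\HZ\ri$ is its quotient by 2. Both module categories are generated by their units, and so are categories of modules over ordinary connective ring spectra. The Picard group of such a ring $A$ is $\Pic(\pi_0A)\times H^0(\Spec\pi_0A,\Z)$, see \cite[Sec.~2.4]{ms}. In both cases this is $C(\mathfrak X,\Z)$.
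\end{proof}

\begin{defn}
A spectrum $E$ is \emph{small} if it is bounded below and $E\ri\simeq0\simeq E\otimes\Q$.
\end{defn}

Small spectra are closed under fibers and under tensoring with bounded below spectra. By \eqref{eq:rational} and (S1), the spectrum $\Gamma f_1\Sph$ is small.

\begin{lem}\label{lem:vanish}
If $\vcd(k)<\infty$, then a small and infinitely effective spectrum $E$ is zero.
\end{lem}
\begin{proof}
By (S4) we have $E/(\ell,\rho)\simeq0$ for every prime $\ell$. Hence $E/\ell\simeq(E/\ell)\ri\simeq0$, and so $E\simeq E\otimes\Q\simeq0$.
\end{proof}

\subsection{Picard groups}
In characteristic zero $\SH(k)$ is generated by dualizable objects, and $\Mod(\HZ)\simeq\DM(k)$ \cite{ro_modules}. Since the unit is compact, a module over a ring spectrum is compact if and only if it is dualizable. In particular, invertible modules are compact.

A finitely generated projective $\GW(k)$-module $P$ determines a retract $\Sph\langle P\rangle$ of a finite sum of copies of $\Sph$, with $[\Sph\langle P\rangle,E]=\Hom_{\GW(k)}(P,\pi_{0,0}E)$ and $\pi_{0,0}\Sph\langle P\rangle=P$. As in \cite{flm}, this gives an injective homomorphism $\Pic(\GW(k))\to\Pic(\SH(k))$. Its composite with the map to $\Pic(\DM(k))$ factors through $\Pic(\pi_{0,0}\HZ)=\Pic(\Z)=0$.

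\section{Some lifting theory}
In this section we pass from motives to motivic spectra along the slice tower. We assume that $\vcd(k)<\infty$ until we reach Theorem \ref{thm:picard}.

\subsection{Limits along the slice tower}
Everything depends on the following estimate.

\begin{lem}\label{lem:estimate}
Let $N$ be a compact motive. For each $d$ there is a constant $C(d)$ such that
\[
\pi_{a,b}\Gamma(s_n\Sph\otimes_\HZ N)(U)=0
\]
whenever $n\ge1$, $U$ is smooth of dimension at most $d$, and $a<n-C(d)$.
\end{lem}
\begin{proof}
By (S2) it is enough to show that $\pi_{a,b}\Gamma(N/\ell)(U)=0$ for $a<-C(d)$, with $C(d)$ independent of $b$ and of the prime $\ell$. We have $\Gamma(N/\ell)\simeq\iHom_\HZ(N^\vee,\Gamma(\HZ/\ell))$. The dual $N^\vee$ lies in the thick subcategory generated by twists of the motives of finitely many smooth schemes $V$. Replacing $U$ by $U\times V$, we may assume that $N=\HZ$.

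For any $E$, the coniveau filtration of $\pi_{a,b}E(U)$ is finite. Its graded pieces are subquotients of sums of the groups $\pi_{a+2c,b+c}E(k(x))$, where $x\in U$ has codimension $c$. So it suffices to find a uniform bound for fields $F$ of transcendence degree at most $d$ over $k$.

The cohomological dimension of $F(\sqrt{-1})$ is at most $t=\vcd(k)+d$. By the norm residue theorem \cite{voe_bk}, the group $\pi_{-i,-j}(\HZ/\ell)(F)$ is $H^i(F,\mu_\ell^{\otimes j})$ for $i\le j$, and it is zero for $i>j$. Multiplication by $\rho$ raises $i$ and $j$ by one, and it is bijective for $i>t$. Indeed, both groups vanish if $\ell$ is odd or $\sqrt{-1}\in F$. Otherwise we use the long exact sequence in Galois cohomology for the quadratic extension $F(\sqrt{-1})/F$. It follows that $\pi_{a,b}\Gamma(\HZ/\ell)(F)=0$ for $a<-t-1$.
\end{proof}

\begin{prop}\label{prop:limit}
Let $N$ be a compact motive, and let $(X_n)_{n\ge1}$ be a tower in $\SH(k)$ with
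\[
\fib(X_{n+1}\to X_n)\simeq\Gamma(s_n\Sph\otimes_\HZ N).
\]
Put $K_n=\fib(\varprojlim_rX_r\to X_n)$. Then:
\begin{enumerate}
\item $\pi_{-1,0}K_n=0$ for $n\gg0$;
\item each $K_n$ is small;
\item there is an integer $w$ such that $K_n$ is $(n-w)$-effective for all $n$.
\end{enumerate}
\end{prop}
\begin{proof}
Choose $w$ such that $N$ is $(-w)$-connective and $(-w)$-effective. For $r\ge n$ put $K_{n,r}=\fib(X_r\to X_n)$. By (S2), this spectrum is $(-w-1)$-connective, $(n-w)$-effective and rationally trivial. Since $K_n=\varprojlim_rK_{n,r}$, Lemma \ref{lem:estimate} and the Milnor sequence give
\begin{equation}\label{eq:range}
\pi_{a,b}K_n(U)=0\qquad\text{for }\dim U\le d\text{ and }a<n-C(d)-1 .
\end{equation}
This proves (1). The range in \eqref{eq:range} is the same for all open subschemes of $U$, so the vanishing also holds for the function field and the semi-localizations of $U$.

Now use the cofiber sequence $K_r\to K_n\to K_{n,r}$. For fixed $a,b$ and $F$, it shows that $\pi_{a,b}K_n(F)\cong\pi_{a,b}K_{n,r}(F)$ when $r\gg0$. Hence $K_n$ is $(-w-1)$-connective and rationally trivial. By \eqref{eq:range} we also have $\pi_{a-j,b-j}K_n(F)=0$ for $j\gg0$, and so $K_n\ri\simeq0$. This proves (2).

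For (3), fix $q<n-w$. We must show that $s_qK_n\simeq0$. Since $s_qK_{n,r}\simeq0$, we have $s_qK_n\simeq s_qK_r$ for all $r\ge n$. Let $F$ have transcendence degree $d$. By (S3),
\[
(\Sigma^{0,-q}s_qK_n)(F)\simeq\bigl|(\Sigma^{0,-q}K_r)(\hat\Delta^\bullet_F)\bigr| .
\]
The homotopy groups in simplicial degree $j$ are $\pi_{a,q}K_r(\hat\Delta^j_F)$. They inject into their values at the function field, so they vanish for $a<q-w-1$, whatever $j$ and $r$ are. A given homotopy group of the realization therefore involves only a finite set of pairs $(a,j)$, and this set does not depend on $r$. By \eqref{eq:range} the group indexed by $(a,j)$ vanishes once $r>a+C(d+j)+1$. Letting $r$ grow, we find that $(\Sigma^{0,-q}s_qK_n)(F)\simeq0$ for all $F$. As $\Sigma^{0,-q}s_qK_n$ is effective, it is zero.
\end{proof}

We will apply this to the tower
\[
R'_n=\cofib(\Gamma f_n\Sph\to\Sph)\simeq R_n\times_{R_n\ri}\Sph\ri ,
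\]
whose layers are the spectra $\Gamma s_n\Sph$.

\begin{cor}\label{cor:complete}
Suppose $W$ is bounded and $\HZ\otimes W$ is a compact motive. Then $W\simeq\varprojlim(R'_n\otimes W)$, and $\pi_{-1,0}(\Gamma f_n\Sph\otimes W)=0$ for $n\gg0$.
\end{cor}
\begin{proof}
Apply Proposition \ref{prop:limit} to $X_n=R'_n\otimes W$ and $N=\HZ\otimes W$. For every $n$, the fiber of $W\to\varprojlim X_r$ is the fiber of a map $\Gamma f_n\Sph\otimes W\to K_n$. Taking $n=1$ shows that it is small, and letting $n$ grow shows that it is infinitely effective. It is zero by Lemma \ref{lem:vanish}. Thus $\Gamma f_n\Sph\otimes W\simeq K_n$, which gives the second claim.
\end{proof}

\subsection{The existence theorem}
In topology, a bounded below spectrum is finite if its total homology is finitely generated. Here is the motivic version.

\begin{thm}\label{thm:finite}
A bounded spectrum $X$ is compact if and only if $\HZ\otimes X$ is a compact $\HZ$-module and $X\ri$ is a compact $\Sph\ri$-module.
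\end{thm}
\begin{proof}
The conditions are clearly necessary. Assume that they hold, put $N=\HZ\otimes X$, and consider the natural map
\[
\theta_E\colon\iHom(X,E)\otimes X\to\iHom(X,E\otimes X).
\]
We will show that $\theta_\Sph$ is an equivalence, which says that $X$ is dualizable. By assumption, $\theta_E$ is an equivalence when $E$ is a module over $\HZ$ or over $\Sph\ri$. It is therefore an equivalence for $E=R'_n$, which is a finite extension of such modules.

Let $W$ be $\Sph$ or $X$. By Corollary \ref{cor:complete}, the tower $\iHom(X,R'_n\otimes W)$ has limit $\iHom(X,W)$. Its layers are
\[
\iHom(X,\Gamma s_n\Sph\otimes W)\simeq\Gamma\bigl(s_n\Sph\otimes_\HZ(N^\vee\otimes W)\bigr),
\]
and $N^\vee\otimes W$ is a compact motive. Let $K_n(W)$ be the spectra that Proposition \ref{prop:limit} attaches to this tower. For every $n$, the fiber of $\theta_\Sph$ is the fiber of a map $K_n(\Sph)\otimes X\to K_n(X)$. It is thus small and infinitely effective, and vanishes by Lemma \ref{lem:vanish}.
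\end{proof}

\begin{thm}\label{thm:existence}
If $\vcd(k)<\infty$, then extension of scalars is a symmetric monoidal equivalence
\[
\SH(k)^\omega\simeq\varprojlim_n\Mod(R_n)^\omega\times_{\varprojlim_n\Mod(R_n\ri)^\omega}\Mod(\Sph\ri)^\omega .
\]
If in addition $k$ has no ordering, then $\SH(k)^\omega\simeq\varprojlim_n\Mod(R_n)^\omega$.
\end{thm}
\begin{proof}
Let $A$ and $B$ be compact, and put $W=\iHom(A,B)$. The spectrum of maps between the images of $A$ and $B$ is $\varprojlim(R'_n\otimes W)(k)$. So the functor is fully faithful by Corollary \ref{cor:complete}.

An object of the target consists of compatible compact $R_n$-modules $N_n$, a compact $\Sph\ri$-module $Y$, and compatible equivalences $R_n\otimes Y\simeq N_n\ri$. Put
\[
N=N_1,\qquad X_n=N_n\times_{N_n\ri}Y,\qquad X=\varprojlim X_n .
\]
By \eqref{eq:layer}, Proposition \ref{prop:limit} applies to $(X_n)$. Since $X_1$ and $K_1$ are bounded, so is $X$. Since $K_1$ is small, \eqref{eq:rational} gives
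\begin{equation}\label{eq:local}
X\ri\simeq Y,\qquad X\otimes\Q\simeq(N\otimes\Q)\oplus(Y\otimes\Q).
\end{equation}

We claim that the map $\varphi\colon\HZ\otimes X\to N$ is an equivalence. It is an equivalence after inverting $\rho$, by \eqref{eq:local}. It is a rational equivalence by \eqref{eq:local} and \eqref{eq:rational}, because $\HZ\otimes\Q$ is idempotent. So its fiber is small. Next, choose $w$ such that $N$ is $(-w)$-effective and each $K_n$ is $(n-w)$-effective. Then every $N_n$ is $(-w)$-effective by \eqref{eq:layer}. Factor $\varphi$ as
\[
\HZ\otimes X\to\HZ\otimes X_n\to\HZ\otimes N_n\to\HZ\otimes_{R_n}N_n\simeq N .
\]
Each of the three maps is an equivalence modulo $(n-w)$-effective spectra. The first has fiber $\HZ\otimes K_n$. The fiber of the second is an $\Sph\ri$-module. For the third, $\Sph\to R_n$ has $n$-effective fiber, so the bar construction $\HZ\otimes R_n^{\otimes\bullet}\otimes N_n$ is constant modulo $(n-w)$-effective spectra. Hence the fiber of $\varphi$ is infinitely effective, and Lemma \ref{lem:vanish} proves the claim.

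Since $\HZ\otimes_{R_n}-$ is conservative, all the maps $R_n\otimes X\to N_n$ are equivalences. By construction they are compatible with each other and with $X\ri\simeq Y$. Finally, $X$ is compact by Theorem \ref{thm:finite}.
\end{proof}

\subsection{Application to Picard groups}
To climb the tower we use a form of Milnor patching.

\begin{lem}\label{lem:patch}
Let $u,v\colon R\to T$ and $m\colon T\to R$ be maps of connective ring spectra with $mu\simeq mv\simeq\mathrm{id}$, and let $\widetilde R=R\times_TR$ be the pullback of $u$ and $v$. Suppose that $J=\fib(m)$ is 1-connective and that its $T$-module structure is restricted along $m$. Then either projection induces a surjection $\Pic(\widetilde R)\to\Pic(R)$.
\end{lem}
\begin{proof}
The cofibers of $u$ and $v$ are equivalent to $J$, so $\widetilde R$ is connective. The symmetric monoidal functor $\Mod(\widetilde R)\to\Mod(R)\times_{\Mod(T)}\Mod(R)$ is fully faithful. Its right adjoint sends a pair $(M_1,M_2)$ with common base change $M_T$ to $M_1\times_{M_T}M_2$. If this pullback is zero, then
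\[
M_2\simeq\cofib(u)\otimes_RM_1,\qquad M_1\simeq\cofib(v)\otimes_RM_2 .
\]
For bounded below modules this forces $M_1\simeq M_2\simeq0$, by induction on connectivity. Both adjoints preserve bounded below objects, so they are inverse equivalences between those objects.

It is now enough to show that $u^*P\simeq v^*P$ for each invertible $R$-module $P$. The $T$-module $Q=v^*P\otimes_T(u^*P)^{-1}$ satisfies $m^*Q\simeq R$. The fiber of $Q\to m^*Q$ is $J\otimes_TQ\simeq J\otimes_Rm^*Q\simeq J$. As $\pi_{-1,0}J=0$, the unit of $R$ lifts to a map $T\to Q$. Its cofiber is killed by $R\otimes_T-$, hence by $J\otimes_T-$, and so is zero.
\end{proof}

\begin{lem}\label{lem:step}
The map $\Pic(R_{n+1})\to\Pic(R_n)$ is surjective for all $n\ge1$.
\end{lem}
\begin{proof}
The square formed by $\Sph$, two copies of $R_n$, and $R_n\otimes R_n$ has total fiber $f_n\Sph\otimes f_n\Sph$, which is $(n+1)$-effective. Applying $t_{n+1}$, we obtain $R_{n+1}\simeq R_n\times_TR_n$ with $T=t_{n+1}(R_n\otimes R_n)$. Multiplication gives a common retraction $m\colon T\to R_n$, whose fiber is $\Sigma s_n\Sph$. By (S2) and Lemma \ref{lem:modules}, the hypotheses of Lemma \ref{lem:patch} hold.
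\end{proof}

\begin{prop}\label{prop:kernel}
If $W\in\SH(k)$ is invertible and the motive $\HZ\otimes W$ is trivial, then $W\simeq\Sph\langle P\rangle$ for an invertible $\GW(k)$-module $P$.
\end{prop}
\begin{proof}
Fix an equivalence $\HZ\otimes W\simeq\HZ$. It gives $s_q\Sph\otimes W\simeq s_q\Sph$ for all $q$, and these spectra are connective. So $1\in\pi_{0,0}(\HZ\otimes W)$ lifts to $R_n\otimes W$ for every $n$. The obstruction to lifting further to $W$ lies in the middle term of the exact sequence
\[
\pi_{-1,0}(\Gamma f_n\Sph\otimes W)\to\pi_{-1,0}(f_n\Sph\otimes W)\to\pi_{-1,0}(f_n\Sph\otimes W\ri).
\]
The left term vanishes for $n\gg0$ by Corollary \ref{cor:complete}. By Lemma \ref{lem:real} we have $W\ri\simeq\Sph\ri$, so the right term vanishes by (S1). We obtain a map $\alpha\colon\Sph\to W$ such that $\HZ\otimes\alpha$ is an equivalence.

The cofiber $Z$ of $\alpha$ is bounded and satisfies $Z\simeq f_1\Sph\otimes Z$. Hence $\Gamma Z\simeq\Gamma f_1\Sph\otimes Z$ is small and infinitely effective, and so it is zero. Thus $\Gamma\alpha$ is an equivalence. The map $\alpha\ri$ is given by a function in $C(\mathfrak X,\Z)$, whose finitely many values are odd by Lemma \ref{lem:real}. If $h$ is their product, then $\alpha$ is an equivalence after inverting $h$. We also have $W[1/2]\simeq\Sph[1/2]$, because $\Gamma W\simeq\Gamma\Sph$ and $W\ri\simeq\Sph\ri$.

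So $P=\pi_{0,0}W$ is free of rank one after inverting either of the coprime integers $2$ and $h$, and is therefore invertible. The canonical map $\Sph\langle P\rangle\to W$ is an equivalence after inverting either integer, and hence is an equivalence.
\end{proof}

We can now drop the assumption on $\vcd(k)$.

\begin{thm}\label{thm:picard}
For every field $k$ of characteristic zero there is a short exact sequence
\[
0\to\Pic(\GW(k))\to\Pic(\SH(k))\to\Pic(\DM(k))\to 0 .
\]
\end{thm}
\begin{proof}
The categories $\SH(k)^\omega$ and $\DM(k)^\omega$ commute with filtered colimits of fields \cite[App.~C]{hoyois}, and so do all three groups. We may thus assume that $k$ is finitely generated over $\Q$, in which case $\vcd(k)<\infty$. In view of Proposition \ref{prop:kernel}, only surjectivity remains.

Let $N$ be an invertible motive. By Lemma \ref{lem:step} there are compatible invertible $R_n$-modules $N_n$ with $N_1=N$. By Lemma \ref{lem:real} there is an invertible $\Sph\ri$-module $Y$ with $\HZ\otimes Y\simeq N\ri$. We lift the resulting map $Y\to N_1\ri$ up the tower $(N_n\ri)$. By \eqref{eq:layer}, the $n$-th obstruction lies in
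\[
[Y,\Sigma s_n\Sph\otimes Y]\cong\pi_{-1,0}(s_n\Sph\ri)=0 .
\]
The induced maps $R_n\otimes Y\to N_n\ri$ are equivalences, since $\HZ\otimes_{R_n}-$ is conservative. We have built an invertible object of the pullback in Theorem \ref{thm:existence}, and hence an invertible spectrum with motive $N$.
\end{proof}

\begin{rem}\label{rem:picgw}
The Milnor square $\GW(k)=W(k)\times_{\F_2}\Z$ identifies $\Pic(\GW(k))$ with the Picard group of the Witt ring $W(k)$, or equally of its reduced quotient. That quotient is $\F_2$ if $k$ has no ordering and $\Z$ if it has one. For a number field with $r\ge1$ real places it is the ring of vectors in $\Z^r$ with entries of equal parity. The Picard group is trivial in all these cases. On the other hand, the Witt ring of $\mathbb R((x))((y))((z))$ is $\Z[(\Z/2)^3]$, whose Picard group is non-trivial \cite[\S50]{cr}. Over this field an invertible spectrum is not determined by its motive.
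\end{rem}

We also need a version with $p$-adic coefficients. Let $\Lambda$ be the $p$-complete topological sphere spectrum. It is flat over the sphere, hence a filtered colimit of finite sums of copies of the sphere. So $-\otimes\Lambda$ preserves connectivity and effectivity, and it tensors homotopy groups with $\Z_p$. Modules over $\HZ\otimes\Lambda$ are motives with $\Z_p$-coefficients.

\begin{prop}\label{prop:padic}
Over $\C$, the map $\Pic(\Sph\otimes\Lambda)\to\Pic(\HZ\otimes\Lambda)$ is an isomorphism.
\end{prop}
\begin{proof}
We repeat this section in $\Mod(\Sph\otimes\Lambda)$, tensoring every ring spectrum with $\Lambda$. The words bounded, effective and small now refer to underlying motivic spectra, so Lemma \ref{lem:vanish} still applies. Lemma \ref{lem:estimate} holds for compact $\HZ\otimes\Lambda$-modules, because $(\HZ\otimes\Lambda)/\ell$ is $\HZ/p$ or zero. The pullback square and the module structures in Lemma \ref{lem:step} can be tensored with $\Lambda$. As $\Sph\ri\simeq0$, the functor $\Gamma$ is the identity and Lemma \ref{lem:real} is not needed. The other arguments are unchanged, except that the proof of Proposition \ref{prop:kernel} now ends when it shows that $\Gamma\alpha=\alpha$ is an equivalence.
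\end{proof}

\section{The Picard group of Hermitian $K$-theory}
We now apply these results, first to very effective Hermitian $K$-theory over any field of characteristic zero, and then to the periodic theory over $\C$.

\subsection{Very effective Hermitian $K$-theory}
We write $\tau_{\le n}$ for truncation in the homotopy $t$-structure.

\begin{lem}\label{lem:postnikov}
For a connective ring spectrum $A$, the map $\Pic(A)\to\Pic(\tau_{\le0}A)$ is an isomorphism.
\end{lem}
\begin{proof}
Put $A_n=\tau_{\le n}A$. If $W$ is a $c$-connective $A$-module, then the fiber of $W\to A_0\otimes_AW$ is $(c+1)$-connective. So $A_0\otimes_A-$ detects the connectivity of bounded below modules. Suppose $W$ is bounded below and $A_0\otimes_AW\simeq A_0$. Then $W$ is connective, the unit lifts to a map $A\to W$, and the cofiber of this map is zero. This proves injectivity. It also shows that a bounded below lift of an invertible $A_0$-module is invertible, provided that the inverse has a bounded below lift too.

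It remains to lift an invertible $A_0$-module $P_0$, which we may take to be connective. Each $A_n\to A_{n-1}$ is a square-zero extension by an $n$-connective module \cite[Cor.~7.4.1.28]{ha}. By Lemma \ref{lem:patch} there are compatible invertible $A_n$-modules $P_n$ lifting $P_0$. They are connective, and $P_n\to P_{n-1}$ has $n$-connective fiber. An $n$-connective spectrum $E$ has $\pi_{a,b}E(U)=0$ for $a-b<n-\dim U$, so the groups $\pi_{a,b}P_n(U)$ stabilize uniformly for $U$ of bounded dimension. Hence $P=\varprojlim P_n$ is connective, and $P\to P_n$ has $n$-connective fiber. The same is then true of both maps in
\[
A_0\otimes_AP\to A_0\otimes_AP_n\to A_0\otimes_{A_n}P_n\simeq P_0 .
\]
As $n$ is arbitrary, the composite is an equivalence.
\end{proof}

\begin{cor}\label{cor:kq}
The maps $\Pic(\SH(k))\to\Pic(\kq)$ and $\Pic(\kgl)\to\Pic(\DM(k))$ are isomorphisms. Hence $\Pic(\kq)\to\Pic(\kgl)$ is surjective with kernel $\Pic(\GW(k))$.
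\end{cor}
\begin{proof}
The unit $\Sph\to\kq$ is an equivalence on $\tau_{\le0}$, see \cite{bac_slices,aro}. So is $\kgl\to s_0\kgl\simeq\HZ$, whose fiber is $\Sigma^{2,1}\kgl$. Now apply Lemma \ref{lem:postnikov} and Theorem \ref{thm:picard}.
\end{proof}

\subsection{Invertible motives from elliptic curves}
From now on $k=\C$ and $p$ is a fixed prime. Chow motives have coefficients in $\Z_p$, and are viewed as $\HZ\otimes\Lambda$-modules. We write $M(U)$ for the motive of $U$, and $\Lef=\Sigma^{2,1}\HZ\otimes\Lambda$.

Let $K$ be an imaginary quadratic field in which $p$ splits, and let $E=\C/\mathcal O_K$. We have $M(E)=\mathbf 1\oplus h_1(E)\oplus\Lef$ and $\End(h_1(E))=\mathcal O_K\otimes\Z_p\cong\Z_p\times\Z_p$. So $h_1(E)=L\oplus\overline L$, where $\mathcal O_K$ acts on $L$ through a chosen embedding $K\to\Q_p$. Each summand has endomorphism ring $\Z_p$, and has Betti homology $\Z_p$, concentrated in degree one. With rational coefficients these are classical rank one motives \cite{schappacher}. We need to know that they are invertible integrally, also for $p=2$. As in Kimura's work on curves \cite{kimura}, we use a symmetric power.

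\begin{lem}\label{lem:cm}
There is an isomorphism $L\otimes\overline L\cong\Lef$. In particular, $L$ is invertible and its inverse is a Chow motive.
\end{lem}
\begin{proof}
Let $\pi\colon E^2\to E^{(2)}$ be the quotient by the swap $\sigma$, so that $\pi^*\pi_*=1+\sigma$ on $M(E^2)$. The swap carries the summand $L\otimes\overline L$ to the different summand $\overline L\otimes L$. So the component of $1+\sigma$ from $L\otimes\overline L$ to itself is the identity, and $L\otimes\overline L$ is a retract of $M(E^{(2)})$.

The surface $E^{(2)}$ is a $\mathbb P^1$-bundle over $E$. Its motive is therefore a finite sum of Tate twists of $\mathbf 1$, $L$ and $\overline L$, all of which have local endomorphism rings. By the Krull--Schmidt theorem, $L\otimes\overline L$ is a sum of some of these terms. Its Betti homology is $\Z_p$ in degree two, which leaves only $\Lef$.
\end{proof}

There are infinitely many imaginary quadratic fields $K_1,K_2,\dots$ in which $p$ splits. Let $L_1,L_2,\dots$ be the associated motives. By Proposition \ref{prop:padic}, $L_i$ and $\overline L_i$ lift to invertible $\Sph\otimes\Lambda$-modules $X_i$ and $\overline X_i$, with
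\[
X_i\otimes_\Lambda\overline X_i\simeq S^{2,1}\otimes\Lambda .
\]
Fix integers $n_1,\dots,n_r$, not all zero. Let $X$ be the tensor product over $\Lambda$ of the $X_i^{\otimes n_i}$, and let $N=\bigotimes L_i^{\otimes n_i}$ be its motive.

\begin{lem}\label{lem:hodge}
For every $j\in\Z$, every composite $\Lef^{\otimes j}\to N\to\Lef^{\otimes j}$ is zero.
\end{lem}
\begin{proof}
For each field embedding $\iota\colon\Q_p\to\C$, the Hodge decomposition gives a tensor functor from Chow motives to bigraded complex vector spaces. If a motive $M$ is sent to a line of type $(u,v)$, put $\epsilon_\iota(M)=u-v$. Then $\epsilon_\iota(\Lef)=0$. The field $K_i$ acts on the two Hodge summands of the first homology of $\C/\mathcal O_{K_i}$ through its two complex embeddings. So $\epsilon_\iota(L_i)=\pm1$, according to the restriction of $\iota$ to $K_i$. For $g\in\mathrm{Aut}(\C)$ we thus have $\epsilon_{g\iota}(L_i)=\chi_i(g)\epsilon_\iota(L_i)$, where $\chi_i$ is the quadratic character of $K_i$.

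A non-zero composite is a non-zero element of $\Z_p$, and would make $N$ and $\Lef^{\otimes j}$ isomorphic in each of these realizations. We would get $\sum_in_i\epsilon_\iota(L_i)\chi_i=0$, which contradicts the linear independence of distinct characters.
\end{proof}

\subsection{The Picard group of complete Hermitian $K$-theory}
We first carry the last lemma over to algebraic $K$-theory. Put $M^{\pm}=\KGL\otimes X^{\pm1}$.

\begin{lem}\label{lem:pairing}
We have $\pi_{a,0}M^\pm=0$ for $a<0$, and the product
\[
\pi_{0,0}M^+\times\pi_{0,0}M^-\to\pi_{0,0}(\KGL\otimes\Lambda)=\Z_p
\]
is zero.
\end{lem}
\begin{proof}
Filter $M^\pm$ by the spectra $f_j\KGL\otimes X^{\pm1}$. The filtration is exhaustive, and its terms become arbitrarily connective as $j$ grows, since $f_j\KGL\simeq\Sigma^{2j,j}\kgl$. Its graded pieces are the Chow motives $\Lef^{\otimes j}\otimes N^{\pm1}$. A Chow motive has $\pi_{a,0}=0$ for $a<0$, because the motivic cohomology $H^{m,q}$ of a smooth scheme vanishes for $m>2q$. This proves the first claim.

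The second claim may be checked rationally. The Chern character gives a multiplicative equivalence $\KGL\otimes\Q\simeq\bigoplus_j\Sigma^{2j,j}\HZ\otimes\Q$, see \cite{cd}. It writes each product as a rational linear combination of composites $\Lef^{\otimes j}\to N\to\Lef^{\otimes j}$, and these vanish by Lemma \ref{lem:hodge}.
\end{proof}

The map $\Sph\to\Sph\otimes\Lambda$ is a $p$-adic equivalence, so there are maps of ring spectra
\[
\Sph\otimes\Lambda\to\Sph^\wedge_p\to\KQ^\wedge_p\to\KGL^\wedge_p .
\]
Since $\pi_{0,0}\Sph[\eta^{-1}]=W(\C)=\F_2$, for $p=2$ we have $\Sph[\eta^{-1}]\otimes\Lambda\simeq\Sph[\eta^{-1}]$. In that case there are also maps $\Sph\otimes\Lambda\to\Sph[\eta^{-1}]\to\KW$.

\begin{thm}\label{thm:rank}
Over $\C$, let $A$ be one of $\Sph^\wedge_p$, $\KQ^\wedge_p$ and $\KGL^\wedge_p$, or let $p=2$ and let $A$ be $\Sph[\eta^{-1}]$ or $\KW$. Then the modules $A\otimes_\Lambda X_i$ are linearly independent in the quotient of $\Pic(A)$ by the bigraded suspensions of $A$. In particular, $\Pic(A)$ has infinite rank. In the first three cases the same holds for $p$-complete modules with the completed tensor product.
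\end{thm}
\begin{proof}
We must show that $A\otimes_\Lambda X$ is not a suspension of $A$. It is enough to treat $\KGL^\wedge_p$ and $\KW$. Dualizable modules over a $p$-complete ring spectrum are $p$-complete, so the last statement follows from the first.

Suppose that $\KGL^\wedge_p\otimes_\Lambda X\simeq(M^+)^\wedge_p$ is a suspension of $\KGL^\wedge_p$. By Bott periodicity, we then have $(M^\pm)^\wedge_p\simeq\Sigma^{\pm n,0}\KGL^\wedge_p$ for some $n$. Lemma \ref{lem:pairing} gives $\pi_{a,0}(M^\pm/p)=0$ for $a<0$, and so $n=0$. Hence there are classes $x^\pm\in\pi_{0,0}(M^\pm)^\wedge_p$ whose product is $1\in\Z_p$. As $\pi_{-1,0}M^\pm=0$, each $x^\pm$ is congruent modulo $p$ to a class coming from $M^\pm$. By Lemma \ref{lem:pairing} their product is divisible by $p$, a contradiction.

Now let $p=2$, and suppose that $\KW\otimes X$ is a suspension of $\KW$. Since $\eta$ is invertible, we may take this suspension to have bidegree $(2j,j)$. Replacing $X$ by $\Sigma^{-2j,-j}X$ does not affect Lemma \ref{lem:pairing}, so we may assume that $j=0$. The Wood sequence \cite[Thm.~3.4]{ro_slices} gives exact sequences
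\[
\pi_{i-1,i-1}(\KQ\otimes X^{\pm1})\xrightarrow{\ \eta\ }\pi_{i,i}(\KQ\otimes X^{\pm1})\to\pi_{i,i}M^\pm\cong\pi_{-i,0}M^\pm ,
\]
and the last group is zero for $i\ge1$. So $\pi_{0,0}(\KQ\otimes X^{\pm1})\to\pi_{0,0}(\KW\otimes X^{\pm1})$ is surjective. Lifting a generator and its inverse, we find two classes whose product in $\pi_{0,0}(\KQ\otimes\Lambda)=\Z_2$ is odd. Their images in $M^\pm$ have the same product, which contradicts Lemma \ref{lem:pairing}.
\end{proof}

\begin{rem}
An invertible module that is cellular is a retract of a finite cell module, so its inverse is cellular too. By Heard's theorem \cite{heard}, an invertible cellular $\KQ^\wedge_2$-module is therefore a suspension of the unit. Thus none of the modules $\KQ^\wedge_2\otimes_\Lambda X$ above is cellular.
\end{rem}

\end{document}
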